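\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\He}{\mathbf{H}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{The singular sets of solutions of Fowler type\\ to the critical equation in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the equation $-\Delta_{\He^n}u=u^{\frac{Q+2}{Q-2}}$ has a solution comparable to $\dist(\cdot,\Lambda)^{-\frac{Q-2}{2}}$ outside a nonempty closed set $\Lambda$ if and only if the Assouad dimension of $\Lambda$ is less than $\frac{Q-2}{2}$. No regularity or symmetry of $\Lambda$ is assumed. As a consequence we determine all the domains of the CR sphere carrying a complete contact form with constant positive Webster curvature and bounded curvature and torsion. The same proof determines the domains of the round sphere carrying a complete conformal metric with constant positive scalar curvature and Ricci curvature bounded below. The solutions are obtained by a Lyapunov--Schmidt reduction, with bubbles placed along a geodesic network in hyperbolic space.
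\end{abstract}

\section{Introduction}

Let $\theta_0$ be the standard contact form of the Heisenberg group $\He^n$, and let $Q=2n+2$. Up to normalization, the form $u^{2/n}\theta_0$ has constant positive Webster curvature exactly when
\begin{equation}\label{Eq}
 -\Delta u=u^{\frac{Q+2}{Q-2}},\qquad u>0,
\end{equation}
where $\Delta$ is the sublaplacian. The entire solutions are the \emph{bubbles} of Jerison and Lee \cite{JL}. The integrability assumption of \cite{JL} has recently been removed, see \cite{CLMR} and \cite{Li}.

On $\R^N$, with $Q=N\ge3$, \eqref{Eq} is the Yamabe equation. Its solutions with a nonremovable singularity at the origin are the Fowler solutions \cite{CGS}. They are comparable to $|x|^{-\frac{N-2}{2}}$, and so they define complete metrics of bounded curvature. Schoen and Yau \cite{SY} raised the problem of describing the closed sets $\Sigma\subset\Sp^N$ whose complement has a complete conformal metric of constant scalar curvature, and showed that in the positive case the Hausdorff dimension of $\Sigma$ is at most $\frac{N-2}{2}$. The negative and the zero case were settled in terms of capacities by Labutin \cite{Lab} and Karakhanyan \cite{Kar}. In the positive case solutions were constructed for finite sets with at least two points and for certain Cantor sets \cite{Sch}, \cite{MP2}, for limit sets of suitable Kleinian groups \cite{SY}, and for disjoint unions of submanifolds \cite{MS}, \cite{Pa}, \cite{MP1}. Two recent preprints deal with the existence of complete metrics for finite subsets of general manifolds \cite{CM} and for closed subsets of the sphere \cite{LZ}.

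Much less has been published in CR geometry. Afeltra \cite{Af1} constructed the analogues of the Fowler solutions on $\He^n\setminus\{0\}$ and proposed them as a first step towards more general singular solutions. A homogeneous solution was found in \cite{Af2}. Guidi, Maalaoui and Martino \cite{GMM} treated the complex equatorial spheres of $\Sp^{2n+1}$ and small perturbations of an equatorial circle, and Case and Takeuchi \cite{CT} obtained periodic solutions on covers of compact manifolds. Chanillo and Yang \cite{CY} estimated the Hausdorff dimension of singular sets.

Here we find all the sets along which a solution can blow up at the rate of the Fowler solutions. The answer involves the \emph{Assouad dimension} $\dim_A\Lambda$. This is the infimum of the numbers $s>0$ such that, for some $A$,
\begin{equation}\label{As}
 \Lambda\cap B(x,r)\text{ is covered by at most }A(r/t)^s\text{ balls of radius }t
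\end{equation}
for all $x$ and all $0<t\le r$. On $\He^n$ and on $\Sp^{2n+1}$ distances are understood in the subriemannian sense.

\begin{theorem}\label{Main}
Let $\G=\He^n$, $n\ge1$, or $\G=\R^N$, $N\ge3$. Let $\Lambda\subsetneq\G$ be closed and nonempty, and let $\rho=\dist(\cdot,\Lambda)$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\dim_A\Lambda<\frac{Q-2}{2}$.
\item[(b)] Equation \eqref{Eq} has a smooth solution on $\G\setminus\Lambda$ such that
\begin{equation}\label{Rate}
 C^{-1}\rho^{-\frac{Q-2}{2}}\le u\le C\rho^{-\frac{Q-2}{2}}.
\end{equation}
\item[(c)] Equation \eqref{Eq} has a smooth supersolution on $\G\setminus\Lambda$ satisfying the lower bound in \eqref{Rate}.
\end{enumerate}
If \eqref{As} holds with $s<\frac{Q-2}{2}$, the constant in (b) can be chosen depending only on $\G$, $A$ and $s$.
\end{theorem}

The theorem solves the positive singular Yamabe problem on the sphere in the class of bounded curvature, in both geometries.

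\begin{theorem}\label{CR}
Let $\Sigma\subsetneq\Sp^{2n+1}$ be closed, with at least two points. The following are equivalent.
\begin{enumerate}
\item[(a)] $\dim_A\Sigma<n$.
\item[(b)] $\Sp^{2n+1}\setminus\Sigma$ has a complete contact form, conformal to the standard one, with bounded torsion, bounded Ricci tensor and constant positive Webster curvature.
\item[(c)] The same holds with Webster curvature merely bounded below by a positive constant.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Riem}
Let $\Sigma\subsetneq\Sp^N$, $N\ge3$, be closed, with at least two points. Then $\Sp^N\setminus\Sigma$ has a complete conformal metric with constant positive scalar curvature and Ricci curvature bounded below if and only if $\dim_A\Sigma<\frac{N-2}{2}$.
\end{theorem}

If $\Sigma$ is a single point there is no complete solution, by \cite{CLMR}, \cite{Li} and \cite{CGS}. So the description of the domains is exhaustive. To our knowledge it is new also in the Riemannian case.

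Every finite set with at least two points satisfies (a), which gives the CR version of Schoen's theorem \cite{Sch}. For a set of $k$ points the constant in \eqref{Rate} depends only on $k$ and $\G$, however the points cluster. A compact $k$-dimensional submanifold of $\Sp^{2n+1}$ tangent to the contact distribution satisfies (a) if and only if $k<n$, and an everywhere transverse one if and only if $k<n-1$. For complex equatorial spheres the latter is the condition found in \cite{GMM}. On the other hand the countable set $\{0\}\cup\{1/j\}_{j\ge1}$, placed on a horizontal line of $\He^1$, does not satisfy (a). We do not address the classification of the solutions with a given singular set.

The bubbles are parametrized by a hyperbolic space $\X$, in which they behave like attracting particles, and a Fowler solution resembles a chain of equally spaced particles on a geodesic. Balanced configurations of this kind go back to Schoen \cite{Sch}; compare \cite{Kap}, \cite{Mal}. To obtain \eqref{Rate} we need an equilibrium that is uniformly dense in the convex hull of $\Lambda\cup\{\infty\}$. Thus the tension of the chains must stay bounded below, although it is perturbed at every scale at which $\Lambda$ branches. We cover the branching part of the hull by a forest of trivalent geodesic trees with long edges. On each edge the tension is then fixed by the length and by the number of bubbles, so perturbations do not accumulate from one edge to the next. The rest of the hull consists of long tubes, which we fill with much weaker chains. A Pohozaev identity for a whole subchain, with an error independent of its length, controls the tension along each chain.

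Section \ref{Prel} contains the notation and Section \ref{Green} the estimates in which \eqref{As} is used. In Section \ref{Constr} we build the configurations. In Section \ref{Aux} we solve the auxiliary equation, and in Section \ref{Bif} the bifurcation equation. The theorems are proved in Section \ref{Final}.

\section{Preliminaries and notation}\label{Prel}

On $\He^n=\C^n\times\R$ we use the product $(z,t)(z',t')=(z+z',t+t'+2\operatorname{Im}z\cdot\overline{z'})$, the dilations $\delta_r(z,t)=(rz,r^2t)$ and the norm $|(z,t)|=(|z|^4+t^2)^{1/4}$. The fields $\de_{x_j}+2y_j\de_t$ and $\de_{y_j}-2x_j\de_t$ are the components of $\nabla$, and $\Delta$ is the sum of their squares. The distance $d(x,y)=|y^{-1}x|$ is comparable to the Carnot--Carath\'eodory distance. On $\R^N$ these symbols have their Euclidean meaning. For local estimates and potential theory see \cite{Fo}, \cite{BLU}. We set
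$$a=\frac{Q-2}{2},\qquad p=1+\frac2a,$$
and $U=((1+|z|^2)^2+t^2)^{-a/2}$ on $\He^n$, $U=(1+|x|^2)^{-a}$ on $\R^N$. Let $L$ be the positive multiple of $-\Delta$ such that $LU=U^p$. After multiplying $u$ by a constant, \eqref{Eq} reads $Lu=u^p$. The Green operator of $L$ is
$$Gf(x)=c_\G\int d(x,y)^{-2a}f(y)\,dy.$$

\subsection{The space of bubbles}
For $P=(\xi,\lambda)\in\X=\G\times(0,\infty)$ let
$$U_P(x)=\lambda^{-a}U(\delta_{1/\lambda}(\xi^{-1}x))\asymp\Big(\frac{\lambda}{\lambda^2+d(x,\xi)^2}\Big)^a.$$
We regard $\X$ as the complex or real hyperbolic space, with curvature in $[-4,-1]$ and boundary $\G\cup\{\infty\}$ (see \cite{Go}, \cite{BH}). The curves $t\mapsto(\xi,e^{-t})$ are unit speed geodesics, and the distance $D$ satisfies
\begin{equation}\label{Dist}
 e^{D(P,P')}\asymp\frac{\lambda^2+\lambda'^2+d(\xi,\xi')^2}{\lambda\lambda'}.
\end{equation}
Equivalently, with $\mu_q(P)=\lambda+d(\xi,q)$,
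\begin{equation}\label{Vert}
 D(P,(q,r))=\Big|\log\frac{r}{\mu_q(P)}\Big|+\log\frac{\mu_q(P)}{\lambda}+O(1).
\end{equation}
An isometry $g$ of $\X$ acts conformally on the boundary. Its action on functions preserves the equation and takes $U_P$ to $U_{gP}$.

Let $\nu_P(x)$ be the unit vector at $P$ pointing to a point $x$ of $\X$ or of its boundary. Since $-a^{-1}\log U_P(x)$ and $-\log\lambda$ are Busemann functions of $P$, for $X\in T_P\X$ we have
\begin{equation}\label{Bus}
 \de_XU_P(x)=a\langle X,\nu_P(x)\rangle U_P(x),\qquad \de_X\log\lambda=\langle X,\nu_P(\infty)\rangle .
\end{equation}
If $c$ is a unit speed geodesic and $x$ is a boundary point, then
\begin{equation}\label{Ric}
 y(t)=-\langle\dot c(t),\nu_{c(t)}(x)\rangle\quad\text{satisfies}\quad 1-y^2\le y'\le2.
\end{equation}
We also use three standard consequences of negative curvature. If $P$ lies on a geodesic segment and $P''$ is the projection of $P'$ on it, then
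\begin{equation}\label{Proj}
 D(P',P)\ge D(P',P'')+D(P'',P)-C.
\end{equation}
Two geodesics issuing from $P$ and passing at bounded distance from $P'$ form an angle $O(e^{-D(P,P')})$. A quasigeodesic is at bounded Hausdorff distance from the geodesic with the same endpoints.

\subsection{The linearized equation}
Let $H_P=\{U_P^{p-1}\de_YU_P\;|\;Y\in T_P\X\}$. For $h\in H_P$ put $\|h\|=|Y|$, so that $|h|\le a\|h\|U_P^p$. The Cayley transform, or the stereographic projection, identifies $U_P^{p+1}dx$ with a multiple of the standard measure of the sphere. It identifies the functions $\de_YU_P/U_P$ with the linear functions, and $\varphi\mapsto U_P^{-1}G(U_P^p\varphi)$ with the inverse of the normalized conformal (sub)laplacian. The kernel of this operator is comparable to the power $2-Q$ of the distance. Hence it is compact on $L^1$, and by H\"older's inequality
\begin{equation}\label{Hol}
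 |G(U_P^p\varphi)|\le C\|\varphi\|_{L^Q(U_P^{p+1}dx)}\,U_P .
\end{equation}
Its eigenspace for the eigenvalue $1/p$ consists exactly of the linear functions. This is classical on the round sphere; for the CR sphere see \cite{MU}, \cite{FL}. The Fredholm alternative in $L^1$ therefore gives the following. If
$$\phi=G(pU_P^{p-1}\phi+h+g),\qquad h\in H_P,\qquad \int U_P^p|\phi|<\infty,$$
and $\phi\perp H_P$ (that is, $\int\phi h'=0$ for all $h'\in H_P$), then
\begin{equation}\label{Nondeg}
 \int U_P^p|\phi|+\|h\|\le C\int U_P^p\,G|g|=C\int U_P|g|.
\end{equation}

\section{Estimates for the Green operator}\label{Green}

Until the end of Section \ref{Bif}, $\Lambda$ is a \emph{finite} nonempty set satisfying \eqref{As} with $0<s<a$. We fix $b,b'$ such that
$$s<b<a<b'<pb.$$
Constants depend only on $\G,A,s$, and in particular not on the cardinality of $\Lambda$.

Let $\Omega=\G\setminus\Lambda$ and $\mathcal C=\Lambda\times(0,\infty)\subset\X$. For $x\in\Omega$ the point $\hat x=(x,\rho(x))$ is at bounded distance from $\mathcal C$. We write
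$$\hat u=\rho^au,\qquad \check f=\rho^{a+2}f,\qquad dm=\rho^{-Q}dx.$$
Then $\int fu=\int\check f\hat u\,dm$, and $\check f=\hat u^p$ if $f=u^p$. The relation $u=Gf$ becomes $\hat u=\K\check f$, where $\K$ has kernel
$$k(x,y)=c_\G\,\rho(x)^a\rho(y)^ad(x,y)^{-2a}$$
with respect to $m$. By \eqref{Dist}, if $P$ is at bounded distance from $\mathcal C$,
\begin{equation}\label{Uhat}
 \hat U_P(x)\asymp e^{-aD(\hat x,P)}.
\end{equation}
Likewise $k(x,y)\asymp e^{-aD(\hat x,\hat y)}$ if $d(x,y)\ge\rho(x)/2$. For $T\ge2$, on $B(x,\rho(x)/T)$ we have $D(\hat x,\hat y)\le C$, and the $m$-integral of $k(x,\cdot)$ over this ball is at most $CT^{-2}$.

\begin{lemma}\label{Growth}
Let $P,P'\in\X$, $t\ge0$ and $\beta>s$. Let the points $P_j$ be $1$-separated and at bounded distance from $\mathcal C$. Then
\begin{equation}\label{Tail}
 \sum_{D(P_j,P)\ge t}e^{-\beta D(P_j,P)}+\int_{D(\hat y,P)\ge t}e^{-\beta D(\hat y,P)}dm\le C_\beta e^{-(\beta-s)t},
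\end{equation}
and for $0\le\alpha<\beta$
\begin{equation}\label{Conv}
 \int e^{-\alpha D(\hat y,P)-\beta D(\hat y,P')}dm\le C_{\alpha,\beta}\,e^{-\alpha D(P,P')}.
\end{equation}
In particular $\K g\le Cg$ for $g=1$ and for $g(x)=e^{-bD(\hat x,P)}$.
\end{lemma}

\begin{proof}
We may assume $P=(0,1)$. If $(q,\lambda)\in\mathcal C$ is within distance $t$ of $P$ and $\lambda\asymp e^{-j}$, then $|j|\le t+C$ and $|q|\le Ce^{(t-j)/2}$. By \eqref{As} these points are covered by $Ce^{s(t+j)/2}$ unit balls of $\X$. Summing over $j$, the part of a fixed neighbourhood of $\mathcal C$ within distance $t$ of $P$ is covered by $Ce^{st}$ unit balls. A unit ball contains boundedly many $P_j$, and contains $\hat y$ for a set of $y$ of bounded $m$-measure. This gives \eqref{Tail}.

Let $c:[0,T]\to\X$ be the geodesic from $P'$ to $P$. By \eqref{Proj} the integrand in \eqref{Conv} is at most
$$C\sum_{0\le j\le T}e^{-\beta j-\alpha(T-j)}e^{-\beta D(\hat y,c(j))},$$
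and \eqref{Conv} follows from \eqref{Tail}. The last statement follows from \eqref{Conv} and the bounds on $k$.
\end{proof}

\section{Construction of a family of approximate solutions}\label{Constr}

We fix a small number $\eta>0$, determined in Section \ref{Bif}. We then take $\ell$ large and set
$$R=\ell^3,\qquad S=\ell^4,\qquad \e=e^{-R}.$$
The symbol $o(1)$ denotes a quantity tending to zero as $\ell\to\infty$, uniformly in all the data other than $\G,A,s,\eta$. Finally, let $\sigma<e^{-3S}$ be so small that all the distances between distinct points of $\Lambda$ lie in $[e^{3S}\sigma,e^{-3S}/\sigma]$. We call \emph{anchors} the points $(q,\sigma)$, $q\in\Lambda$, together with one point $(q_0,1/\sigma)$, $q_0\in\Lambda$. They serve to truncate the configuration, and will disappear when $\sigma\to0$.

\subsection{The forest}
A \emph{fork} is a pair of distinct points of $\Lambda$, and its \emph{size} is their distance. Given a fork $F$ of size $r$ and $y\in F$, choose a point $y'$ of $\Lambda\cap\overline B(y,\e r)$ farthest from $y$. We call $\{y,y'\}$ a \emph{child} of $F$. It is either a fork or a singleton, which we call a \emph{leaf}. With $r'=\max(d(y,y'),\sigma)$, the \emph{leg} joining $F$ to this child is $\{y\}\times[r',r]\subset\mathcal C$. By construction
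\begin{equation}\label{Empty}
 \Lambda\cap\{r'<d(y,\cdot)\le\e r\}=\emptyset.
\end{equation}
The points of the child and of its descendants lie within $2r'\le2\e r$ of $y$. Starting from a fork, the \emph{root}, and iterating, we obtain a finite binary tree $\T$. Let $r_\T$ be the size of its root and $\Lambda_\T$ the set of the points occurring in it.

We choose trees one after the other. A fork of size $r$ is \emph{free} if one of its points has distance at least $r/\e$ from all the sets $\Lambda_\T$ already chosen. The next root is a free fork of maximal size. We stop when no fork is free.

\begin{lemma}\label{Forest}
(i) Two legs with no fork in common have distance at least $R-C$.

(ii) If $y\in\Lambda_\T$ and $\sigma\le\lambda\le r_\T$, then $(y,\lambda)$ is within $C$ of a leg.

(iii) If $q\ne q'$ are in $\Lambda$, then $(q,d(q,q'))$ is within $2R+C$ of a leg.
\end{lemma}

\begin{proof}
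(i) Consider two such legs in the same tree. If one descends from the other, their ranges of $\lambda$ are separated by a factor $\e$. Otherwise they descend from the two points of a fork, of size $r$ say. Then their base points are at least $r/2$ apart, $\lambda\le r$ on both, and $\lambda\le\e r$ on one of them. Now take legs in different trees, and let $r$ be the size of the later root. The base points are at least $r/2\e$ apart, and $\lambda\le r$ on the later leg. In each case \eqref{Dist} gives the claim.

(ii) The point $y$ is a leaf. The ranges $[r',r]$ of the legs leading to it cover $[\sigma,r_\T]$, and their base points are within $2r'$ of $y$.

(iii) Let $\T$ be the tree after whose choice $\{q,q'\}$ ceases to be free. Then $r_\T\ge d(q,q')$ and $\dist(q,\Lambda_\T)\le2d(q,q')/\e$. Apply (ii) and \eqref{Dist}.
\end{proof}

For a fork $\{y,y'\}$ which is not a root, let $V\in\X$ maximize $\lambda^aU_P(y)U_P(y')$. When $y=0$ and $|y'|=1$ this function tends to zero at infinity in $\X$, uniformly in $y'$. So by scaling $V$ exists and is within $C$ of $(y,d(y,y'))$. By \eqref{Bus},
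\begin{equation}\label{Steiner}
 \nu_V(y)+\nu_V(y')+\nu_V(\infty)=0.
\end{equation}
To this fork we assign a point $\exp_V\zeta$, called a \emph{junction}, where $\zeta\in T_V\X$, $|\zeta|\le\eta$, is a parameter. To a leaf $y$ we assign the anchor $(y,\sigma)$. We join by geodesic segments each junction to the points of its two children, and the points of the two children of each root to each other. These segments are the \emph{edges}.

By \eqref{Dist} each edge is at bounded Hausdorff distance from a leg, or from the union of the two legs of a root. So edges have length at least $R-C$, and edges with no common endpoint have distance at least $R-C$. The three edges at a junction $P$ leave it in the directions
\begin{equation}\label{Dir}
 \nu_P(y)+o(1),\qquad\nu_P(y')+o(1),\qquad\nu_P(\infty)+o(1),
\end{equation}
which form angles $2\pi/3+O(\eta)+o(1)$.

\subsection{The gaps}
For a nonempty $K\subseteq\Lambda$ put
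$$r_1=\max(\diam K,\sigma),\qquad r_2=\min(\dist(K,\Lambda\setminus K),1/\sigma).$$
We call $K$ a \emph{cluster} if $r_2\ge e^{2S}r_1$. Two clusters are nested or disjoint, since otherwise each would have larger diameter than the other. Suppose that $K$ is a cluster and that no $\Lambda_\T$ meets both $K$ and $\Lambda\setminus K$. We then choose $q\in K$ and call the segment $\{q\}\times[r_1,r_2]$ a \emph{gap}. Every anchor, every point of an edge and every point of another gap satisfies
\begin{equation}\label{Outside}
 \mu_q\le Cr_1\qquad\text{or}\qquad\mu_q\ge r_2/C.
\end{equation}
For anchors this is clear. The first alternative holds for the trees and clusters contained in $K$. The second holds for those disjoint from $K$ and for the clusters containing $K$.

\subsection{The bubbles}
Write each edge or gap as $\gamma([0,T])$, where $\gamma:\R\to\X$ is a unit speed geodesic. For a gap we take $\gamma(t)=(q,r_2e^{-t})$. For an edge put $M+1=\lfloor T^0/\ell\rfloor$, where $T^0$ is its length when the parameters of the junctions vanish. For a gap put $M+1=\lfloor T/S\rfloor$. We introduce parameters $\theta_1,\dots,\theta_M$ with
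$$|\theta_k|\le\eta^2\ \text{ on an edge},\qquad|\theta_k|\le S/4\ \text{ on a gap}.$$
They determine $0=t_0<\dots<t_{M+1}=T$ through the conditions $\ell_k=\ell_0+\theta_k$, where $\ell_k=t_{k+1}-t_k$. Thus
\begin{equation}\label{Spacing}
 \ell_k=\ell+O(\eta^2)+o(1)\ \text{ on an edge},\qquad S/2\le\ell_k\le2S\ \text{ on a gap}.
\end{equation}
On the edge or gap we place the points
$$P_k=\exp_{\gamma(t_k)}\zeta_k,\qquad\zeta_k\perp\dot\gamma(t_k),\quad|\zeta_k|\le\eta^3,\qquad1\le k\le M.$$
The endpoints of an edge are denoted by $P_0$ and $P_{M+1}$. The remaining parameters range in a contractible set, so the normal spaces can be trivialized continuously and isometrically. Hence all the parameters $\zeta,\theta_k,\zeta_k$ together range in a finite product $\mathcal M$ of closed Euclidean balls.

Let $\{P_i\}$ be the family of all these points, junctions and anchors. When we work on one edge or gap we use the local numbering above. The approximate solution is
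$$W=\sum_iU_i,\qquad U_i=U_{P_i}.$$
The $P_i$ are at bounded distance from $\mathcal C$. By \eqref{Dir}, \eqref{Outside}, \eqref{Spacing} and Lemma \ref{Forest}, the distances $D_{ij}=D(P_i,P_j)$ are at least $\ell/2$ for $i\ne j$.

\begin{lemma}\label{Config}
(i) Every $(q,\lambda)\in\mathcal C$ with $\sigma\le\lambda\le1/\sigma$ is within $CS$ of some $P_i$. Each endpoint of a gap is within $3R$ of some $P_i$.

(ii) Let $e$ be an edge, and let $J'$ be the set of the $j$ such that $P_j$ is placed neither on $e$ nor on an adjacent edge. Then
$$\sum_{P_i\text{ on }e}\ \sum_{j\in J'}e^{-bD_{ij}}=o(e^{-a\ell}).$$
\end{lemma}

\begin{proof}
(i) Let $\mathcal D$ consist of $\sigma$, $1/\sigma$ and the numbers $d(q,q')$, $q'\in\Lambda\setminus\{q\}$. If $r\in\mathcal D$, by Lemma \ref{Forest}(iii) the point $(q,r)$ is within $2R+\ell+C$ of some $P_i$. This proves the second statement, and also the first if $\mathcal D$ meets $[e^{-2S}\lambda,e^{2S}\lambda]$. Otherwise $K=\Lambda\cap B(q,\lambda)$ is a cluster with $r_1\le\lambda\le r_2/2$. If it gives rise to a gap we are done. If not, some $\Lambda_\T$ meets both $K$ and its complement. Then $r_\T\ge r_2/2$, and Lemma \ref{Forest}(ii) applies.

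(ii) The points $P_j$, $j\in J'$, have distance at least $R-C$ from $e$. By \eqref{Proj} the sum over $i$ is at most $Ce^{-b\dist(P_j,e)}$. Let $\{y\}\times[r',r]$ be a leg of $e$, and let $(q,\lambda)\in\mathcal C$ be within $C$ of $P_j$. We cannot have $2r'<\lambda+d(q,y)<\e r$, because by \eqref{Empty} the point $(q,\lambda)$ would then be within $C$ of the leg. By \eqref{Vert}, the distance from $P_j$ to the leg is therefore attained, up to a constant, on $\{y\}\times(\{r'\}\cup[\e r,r])$. This set is covered by $CR$ unit balls. So by \eqref{Tail} the double sum is at most $CRe^{-(b-s)R}$.
\end{proof}

\section{Non degeneracy and the auxiliary equation}\label{Aux}

We perform the reduction in a weighted supremum norm, in the manner of \cite{DFM}. Write $D_i(x)=D(\hat x,P_i)$ and $H_i=H_{P_i}$. For each $x$ at most one index has $D_i(x)<\ell/4$. By \eqref{Uhat} and \eqref{Tail} we get, uniformly on $\Omega$,
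\begin{equation}\label{What}
 \hat W\le C,\qquad\hat W=\max_i\hat U_i+o(1),\qquad\hat W^p=\sum_i\hat U_i^p+o(1).
\end{equation}

\begin{lemma}\label{Linear}
Let $\ell$ be large and let $\check g$ be bounded and continuous on $\Omega$. There are unique $h_i\in H_i$ and $\phi$, with $\hat\phi$ bounded and continuous, such that
$$\phi=G\Big(pW^{p-1}\phi+\sum_ih_i+g\Big),\qquad\phi\perp H_i\ \text{ for all }i.$$
They satisfy $\mathcal N:=\|\hat\phi\|_\infty+\max_i\|h_i\|\le C\|\check g\|_\infty$.
\end{lemma}

\begin{proof}
Since $\hat W$ vanishes at infinity in $\Omega$, the operator $\hat\phi\mapsto\K(\hat W^{p-1}\hat\phi)$ is compact. So the problem is Fredholm of index zero, and it suffices to prove the estimate.

We apply \eqref{Nondeg} at $P_i$, with source
$$g_i=g+p(W^{p-1}-U_i^{p-1})\phi+\sum_{j\ne i}h_j.$$
The function $|\check g_i-\check g|$ is at most $C\mathcal N$ everywhere, and at most $o(1)\mathcal N$ where $D_i<\ell/4$. By \eqref{Tail},
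\begin{equation}\label{Inner}
 \int\hat U_i^p|\hat\phi|\,dm+\|h_i\|\le C\|\check g\|_\infty+o(1)\mathcal N.
\end{equation}
Next,
$$|\hat\phi(x)|\le p\int k(x,y)\hat W^{p-1}|\hat\phi|\,dm(y)+C\max_i\|h_i\|+C\|\check g\|_\infty .$$
Fix $T$, independent of $\ell$, so large that the points $y$ with $d(x,y)\le\rho(x)/T$, or $D(\hat x,\hat y)\ge T$, or $\min_iD_i(y)\ge T$, contribute at most $\mathcal N/2$ to the first term. If $\ell>8T$, all the remaining points satisfy $D_i(y)<T$ for one and the same $i$. At these points $k\hat W^{p-1}\le C_T\hat U_i^p$. So \eqref{Inner} gives $\mathcal N\le(\frac12+o(1))\mathcal N+C\|\check g\|_\infty$.
\end{proof}

\begin{prop}\label{Auxiliary}
For $\ell$ large there are $u>0$ and $h_i\in H_i$, depending continuously on the point of $\mathcal M$, such that
$$u=Gf,\qquad f=u^p+\sum_ih_i,$$
$$\|\hat u-\hat W\|_\infty+\max_i\|h_i\|=o(1),\qquad u\ge(1-o(1))W.$$
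Moreover there is $\ell_*\le\ell/8$, tending to infinity with $\ell$, such that on the \emph{cores} $E_i=\{D_i\le\ell_*\}$ both $u/U_i$ and $W/U_i$ are $1+o(1)$.
\end{prop}

\begin{proof}
We first replace $u^p$ with $\max(u,W/2)^p$ and look for $u=W+\phi$. This is the problem of Lemma \ref{Linear} with
$$g=\max(W+\phi,W/2)^p-\sum_iU_i^p-pW^{p-1}\phi.$$
By \eqref{What}, $\|\check g\|_\infty=o(1)$ for $\phi=0$. The Lipschitz constant of $\hat\phi\mapsto\check g$ on the ball $\|\hat\phi\|_\infty\le r$ tends to zero with $r$. Indeed $t^{p-1}$ is uniformly continuous on bounded intervals, and the truncation acts only where $\hat W\le2r$. The contraction theorem gives a solution of size $o(1)$, continuous in the parameters.

On $E_i$ we have $\hat U_i\ge e^{-a\ell_*}/C$. So the last statement holds if $\ell_*$ grows slowly enough. Since $\sum|h_i|=o(W^p)$, the source $f$ is positive, and $f=(1+o(1))U_i^p$ on $E_i$. By \eqref{Tail},
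\begin{equation}\label{Core}
 \int_{\G\setminus E_i}U_i^{p+1}=o(1).
\end{equation}
The cores are disjoint, so \eqref{Hol} yields $u\ge\sum_iG(f1_{E_i})\ge(1-o(1))W$. In particular the truncation is inactive.
\end{proof}

\section{The bifurcation equation}\label{Bif}

We now choose the parameters so that $h_i=0$ whenever $P_i$ is not an anchor.

\subsection{The force on a chain}
A nonempty set of indices $I$ is a \emph{chain} if the points $P_i$, $i\in I$, are within distance $1$ of a geodesic $\gamma$. By \eqref{Proj},
\begin{equation}\label{Lac}
 \sum_{i\in I}e^{-\beta D_i}\le C\max_{i\in I}e^{-\beta D_i}\qquad(\beta\ge b).
\end{equation}
We write $W_I=\sum_IU_i$ and $h_I=\sum_Ih_i$. Thus $W_I^p\le C\sum_IU_i^p$.

Fix a continuous $\chi_0:\R\to[0,1]$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$, and put $\chi=\chi_0(u/W_I)$. We split $u=v+w$, where
$$w=Gf_I,\qquad f_I=(1-\chi)(u^p+h_{I^c}),\qquad v=G\big(\chi(u^p+h_{I^c})+h_I\big).$$
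Here $u^p+h_{I^c}=(1+o(1))u^p$, so $f_I\ge0$. Moreover $f_I=0$ on $E_i$ for $i\in I$, and $f_I=(1+o(1))U_j^p$ on $E_j$ for $j\notin I$.

Let $X$ be the Killing field generating the unit speed translations along $\gamma$. Let $Z$ be its infinitesimal action on functions, so that $ZU_P=\de_{X(P)}U_P$. If $\gamma(t)=(0,e^{-t})$, then $Zv=\frac{d}{dr}\big|_{r=1}r^av\circ\delta_r$. We define
$$\F(I,X)=-\int h_I\,Zv.$$
Integrating by parts and using dominated convergence, one sees that $\F$ is continuous in the parameters. A singleton $\{i\}$ is a chain for every geodesic through $P_i$. The generators of the translations along these geodesics form a vector space isomorphic to $T_{P_i}\X$. So $\F(\{i\},\cdot)$ is a linear form on $T_{P_i}\X$.

\begin{lemma}\label{Force}
Uniformly with respect to the chain $I$, we have $v=(1+o(1))W_I$ and
\begin{equation}\label{ForceEq}
 \F(I,X)=\sum_{i\in I}\int f_I\,ZU_i+o(1)\int f_IW_I.
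\end{equation}
Moreover, if $k\in I$ and $h_k=U_k^{p-1}\de_YU_k$, then for a constant $c_0>0$
\begin{equation}\label{Mult}
 \int h_k\,Zv=c_0\langle X(P_k),Y\rangle+o(|Y|).
\end{equation}
\end{lemma}

\begin{proof}
Call a function $e$ \emph{negligible} if $|e|\le C$ and $\|e\|_{L^Q(U_i^{p+1}dx)}=o(1)$ for every $i\in I$. By \eqref{Core}, a bounded function which is $o(1)$ on the cores $E_i$, $i\in I$, is negligible. Hence $Lv=(1+e)\sum_IU_i^p$ with $e$ negligible. By \eqref{Hol},
$$\psi:=v-W_I=o(W_I),\qquad w\ge\sum_{j\notin I}G(f_I1_{E_j})\ge(1-o(1))W_{I^c}.$$

We claim that
\begin{equation}\label{Rem}
 \mathcal R:=Lv-v^p-h_I=(p+e_1)W_I^{p-1}w,\qquad e_1\text{ negligible}.
\end{equation}
Where $u\le2W_I$ we have $\mathcal R=(v+w)^p-v^p+h_{I^c}$ and $|h_{I^c}|=o(W_{I^c}^p)=o(W_I^{p-1}w)$. By the mean value theorem $e_1$ is bounded there, and is $o(1)$ on the cores. Where $u>2W_I$ we have $w\ge W_I/2$ and $|\mathcal R|\le CW_I^p$. This proves \eqref{Rem}.

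The rest of the proof is conformally invariant, so we may assume $\gamma(t)=(0,e^{-t})$. Let $A_r=\{r\le|x|<2r\}$ and $A_r^*=\{r/2\le|x|<4r\}$. On $A_r^*$ the function $W_I$ is comparable to a constant $W_r\le Cr^{-a}$, and to $U_i$ for some $i\in I$. Denote by $\|\cdot\|_{q,E}$ the $L^q$ norm for the normalized Lebesgue measure on $E$. Since $p+1=(p-1)Q/2$,
$$\big(r^2W_r^{p-1}\|e\|_{Q,A_r^*}\big)^Q\le C\big(r^2W_r^{p-1}\big)^{Q/2}\int|e|^QU_i^{p+1}=o(1).$$
The interior $L^Q$ estimate for $L$ controls two horizontal derivatives, hence all Euclidean first derivatives. After scaling it gives
\begin{equation}\label{Zpsi}
 \|Z\psi\|_{Q,A_r}\le C\sup_{A_r^*}|\psi|+Cr^2\|L\psi\|_{Q,A_r^*}=o(W_r).
\end{equation}
Summing over dyadic $r$ we get $\int U_k^p|Z\psi|=o(1)\int U_k^pW_I=o(1)$. We also have $|ZU_i|\le CU_i$ for $i\in I$, and $\int U_k^p(W_I-U_k)=o(1)$. This proves \eqref{Mult}.

Next, $\|w\|_{Q/(Q-1),A_r}\le C\|w\|_{1,A_r}$. Indeed for the kernel $d(\cdot,y)^{-2a}$ both sides are comparable to $(r+|y|)^{-2a}$, and $f_I\ge0$. By \eqref{Rem}, \eqref{Zpsi} and H\"older's inequality on each dyadic annulus,
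\begin{equation}\label{Small}
 \int|\mathcal R\,Z\psi|=o(1)\int W_I^pw=o(1)\sum_{i\in I}\int U_i^pw=o(1)\int f_IW_I.
\end{equation}

Put $v_r=r^av\circ\delta_r$. The integral $\int v_r^{p+1}$ is constant, and $\int v_rLv=\int v_{1/r}Lv$ by the symmetry of $G$. We may differentiate at $r=1$, since $\int W_I^p|Zv|<\infty$. This gives the Pohozaev identities $\int v^pZv=\int Lv\,Zv=0$. Therefore $\F(I,X)=\int\mathcal R\,Zv$. By \eqref{Rem},
$$\mathcal R\,ZW_I=w\sum_{i\in I}\big(pU_i^{p-1}ZU_i+e_2U_i^p\big),\qquad e_2\text{ negligible}.$$
Now $\int wg=\int f_I\,Gg$ and $G(pU_i^{p-1}ZU_i)=ZU_i$, while $G(e_2U_i^p)=o(U_i)$ by \eqref{Hol}. Together with \eqref{Small} this proves \eqref{ForceEq}.
\end{proof}

\begin{lemma}\label{Decay}
We have $\check f_I\le C\Phi^p$, where $\Phi=\sum_{j\notin I}e^{-bD_j}\le C$.
\end{lemma}

\begin{proof}
Where $f_I\ne0$ we have $u\ge2W_I$. Hence $u\le3w$ and $f_I\le6u^{p-1}w\le Cw^p$. Given $\kappa>0$, choose $T$ such that, for $\ell$ large, $6\hat u^{p-1}\le\kappa$ where all the $D_i$ exceed $T$. For $i\in I$ the function $f_I$ vanishes on $\{D_i\le T\}\subset E_i$. So $\check f_I\le\kappa\hat w+C_\kappa\Phi$, that is
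$$\hat w\le\kappa\K\hat w+C_\kappa\K\Phi.$$
The function $\hat w$ is bounded, and $\K1\le C$, $\K\Phi\le C\Phi$ by Lemma \ref{Growth}. For $\kappa$ small, iteration gives $\hat w\le C\Phi$.
\end{proof}

\subsection{Existence of an equilibrium}
We define a continuous vector field on $\mathcal M$. The component corresponding to the parameter $\zeta$ of a junction $P_i$ is $\F(\{i\},\cdot)$, carried to $T_V\X$ by parallel transport along the radial geodesic. The component corresponding to $\zeta_k$ is $\F(\{k\},\cdot)$, carried in the same way to $\gamma(t_k)$ and restricted to $\dot\gamma(t_k)^\perp$. The component corresponding to $\theta_k$ is $\F(\{1,\dots,k\},X_\gamma)$, where $X_\gamma$ generates the translations along $\gamma$.

\begin{prop}\label{Inward}
If $\eta$ is small and then $\ell$ is large, the following holds. Whenever one of the parameters lies on the boundary of its ball, its scalar product with the corresponding component of the field is negative.
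\end{prop}

\begin{proof}
Let $\gamma^\pm=\gamma(\pm\infty)$. Translations along $\gamma$ shift the Busemann functions of $\gamma^\pm$ at unit rate, so
\begin{equation}\label{Long}
 \langle X_\gamma(P),\nu_P(\gamma^\pm)\rangle=\pm1.
\end{equation}
When $\zeta$ or $\zeta_k$ is on the boundary of its ball, let $X_{\rm out}$ be the unit tangent of the radial geodesic at its endpoint. For $|\zeta_k|=\eta^3$, \eqref{Ric} gives
\begin{equation}\label{Trans}
 \langle X_{\rm out},\nu_{P_k}(\gamma^\pm)\rangle\le-\tanh\eta^3.
\end{equation}

\emph{Edges and junctions.} Let $I$ be an interval of interior indices of an edge, and let $J$ index the other points placed on that edge or on the adjacent ones. Alternatively, let $I$ consist of a junction, and let $J$ index the other points on its three edges. Let $J'$ be the set of the remaining indices.

The set $J$ is a union of at most five chains. By Lemma \ref{Decay} and \eqref{Lac},
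$$\check f_I\le C\sum_Je^{-pbD_j}+C\sum_{J'}e^{-bD_j}.$$
Since $b'<pb$ and $f_I=(1+o(1))U_j^p$ on $E_j$ for $j\in J$, it follows that
$$\Big|\check f_I-\sum_J\hat U_j^p\Big|\le o(1)\sum_Je^{-b'D_j}+C\sum_{J'}e^{-bD_j}.$$
With $\omega=\int U^p$ we have
$$\int U_j^p\,ZU_i=a\omega e^{-aD_{ij}}\big(\langle X(P_i),\nu_{P_i}(P_j)\rangle+o(1)\big).$$
To see this, move $P_i$ to $(0,1)$ and $P_j$ to $(0,\lambda)$, $\lambda=e^{-D_{ij}}$. Then $\omega^{-1}\lambda^{-a}U_j^p$ is an approximate identity, and \eqref{Bus} applies. Hence \eqref{ForceEq}, \eqref{Conv} and Lemma \ref{Config}(ii) give
\begin{equation}\label{Pairs}
 \F(I,X)=a\omega\sum_{i\in I,\,j\in J}e^{-aD_{ij}}\big(\langle X(P_i),\nu_{P_i}(P_j)\rangle+o(1)\big)+o(e^{-a\ell}).
\end{equation}
For a junction the sum over $J'$ is estimated directly by \eqref{Tail}, since there $D_{ij}\ge R-C$.

At most $Cl$ pairs in $I\times J$ are $l$ steps apart in the network. For these pairs $D_{ij}\ge l(\ell-1)-C$, by \eqref{Dir} and \eqref{Proj}. So in \eqref{Pairs} we may keep only neighbouring pairs. For these, $D(P_k,P_{k+1})=\ell_k+O(\eta^3)$ and $\nu_{P_k}(P_{k\pm1})=\nu_{P_k}(\gamma^\pm)+o(1)$.

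By \eqref{Trans} and \eqref{Spacing} we get $\F(\{k\},X_{\rm out})<0$ when $|\zeta_k|=\eta^3$. By \eqref{Long},
$$\F(\{1,\dots,k\},X_\gamma)=a\omega e^{-a\ell_0}\big(e^{-a\theta_k}-1+O(\eta^3)+o(1)\big),$$
which has the sign of $-\theta_k$ when $|\theta_k|=\eta^2$. At a junction $P_i$ with $|\zeta|=\eta$, \eqref{Dir} and \eqref{Spacing} give
$$\F(\{i\},X_{\rm out})=-a\omega e^{-a\ell}\big(y_1(\eta)+y_2(\eta)+y_3(\eta)+O(\eta^2)+o(1)\big).$$
Here $y_1,y_2,y_3$ are the functions \eqref{Ric} along the radial geodesic, for the three boundary points in \eqref{Steiner}. By \eqref{Steiner}, $\sum y_j(0)=0$ and $\sum y_j(0)^2\le3/2$. So $\sum y_j'\ge1$ on $[0,\eta]$, and $\F(\{i\},X_{\rm out})<0$.

\emph{Gaps.} Let $I=\{j,\dots,k\}$ be an interval of indices on a gap. Put
$$\e^-=e^{-a\ell_{j-1}},\qquad\e^+=e^{-a\ell_k},\qquad t(x)=\log\frac{r_2}{d(x,q)},\qquad\kappa=pb-a>0.$$
Split $\Omega$ into $\Omega^-=\{t(x)\le t_j-S/4\}$, $\Omega^+=\{t(x)\ge t_k+S/4\}$ and the rest $\Omega^0$. Let $\tau^-,\tau^+,\tau^0$ be the integrals of $f_IW_I$ over these sets. We claim that
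\begin{equation}\label{Tau}
 \tau^0\le\mathcal E,\qquad e^{-CR}\e^\pm\le\tau^\pm\le C\e^\pm+\mathcal E,\qquad\mathcal E=Ce^{-\kappa S/4}(\e^-+\e^+).
\end{equation}

Suppose first that $t=t(x)\in[t_{j-1}+1,t_{k+1}-1]$. Then $\hat x$ is within $C$ of $\gamma(t)$. By \eqref{Outside}, \eqref{Vert} and \eqref{Tail},
$$\Phi\le Ce^{-b(t-t_{j-1})}+Ce^{-b(t_{k+1}-t)},\qquad\hat W_I\le C\min\big(e^{-a(t_j-t)},e^{-a(t-t_k)}\big).$$
By Lemma \ref{Decay},
$$\check f_I\hat W_I\le C\e^-e^{-\kappa(t-t_{j-1})}+C\e^+e^{-\kappa(t_{k+1}-t)}.$$
In this range a unit interval of values of $t$ corresponds to a set of bounded $m$-measure.

If $t(x)\le t_{j-1}+1$, then $\check f_I\le C$, and $\hat W_I\le C\e^-e^{-aD(\hat x,\gamma(t_{j-1}))}$ by \eqref{Vert}. So this region contributes at most $C\e^-$. Likewise the region $t(x)\ge t_{k+1}-1$ contributes at most $C\e^+$. This proves the upper bounds in \eqref{Tau}.

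There is a point $P_i$, $i\notin I$, within $3R$ of $\gamma(t_{j-1})$: it is $P_{j-1}$ if $j>1$, and it is given by Lemma \ref{Config}(i) if $j=1$. Its core lies in $\Omega^-$. On the core $\check f_I\ge\hat U_i^p/2$ and $\hat W_I\ge e^{-CR}\e^-$. Since $\int_{E_i}\hat U_i^p\,dm\ge1/C$, we get the lower bound for $\tau^-$. The one for $\tau^+$ is symmetric, and \eqref{Tau} is proved.

As $R=o(S)$, \eqref{Tau} gives $\tau^0=o(\tau^-+\tau^+)$. For $i\in I$ and $x\in\Omega^\pm$ we have $\nu_{P_i}(x)=\nu_{P_i}(\gamma^\pm)+o(1)$. From \eqref{ForceEq}, \eqref{Bus}, \eqref{Trans} and \eqref{Long} we obtain
\begin{align*}
 \F(\{k\},X_{\rm out})&\le(-a\tanh\eta^3+o(1))(\tau^-+\tau^+)<0\qquad\text{if }|\zeta_k|=\eta^3,\\
 \F(\{1,\dots,k\},X_\gamma)&=a(\tau^+-\tau^-)+o(\tau^-+\tau^+).
\end{align*}
In the second formula $\e^+=e^{-a\theta_k}\e^-$. By \eqref{Tau}, $\tau^+=o(\tau^-)$ if $\theta_k=S/4$, and $\tau^-=o(\tau^+)$ if $\theta_k=-S/4$. This gives the required sign.
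\end{proof}

\begin{prop}\label{Equilibrium}
There is a point of $\mathcal M$ at which $h_i=0$ whenever $P_i$ is not an anchor.
\end{prop}

\begin{proof}
Consider the map that adds the vector field to a point of $\mathcal M$ and then takes the nearest point of $\mathcal M$. By Brouwer's theorem it has a fixed point. By Proposition \ref{Inward} the field vanishes there.

Write $h_i=U_i^{p-1}\de_{Y_i}U_i$. At a junction \eqref{Mult} gives $Y_i=o(|Y_i|)$, so $Y_i=0$. On an edge or gap we argue by induction on $k$. If $h_1=\dots=h_{k-1}=0$, then $h_{\{1,\dots,k\}}=h_k$. So \eqref{Mult} gives $\langle X,Y_k\rangle=o(|Y_k|)$ both for $X=X_\gamma(P_k)$ and for the parallel transports $X$ of the unit normals to $\gamma$ at $\gamma(t_k)$. Since $X_\gamma(P_k)$ differs by $O(\eta^3)$ from the parallel transport of $\dot\gamma(t_k)$, we conclude that $Y_k=0$.
\end{proof}

\section{Proof of the main Theorems}\label{Final}

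\begin{proof}[Proof of Theorem \ref{Main}]
(a)$\Rightarrow$(b). Fix $\eta$ and $\ell$, depending only on $\G,A,s$, such that the previous results hold. Suppose first that $\Lambda$ is finite. Let $u_\sigma$ be the function given by Propositions \ref{Auxiliary} and \ref{Equilibrium}. Then $\hat u_\sigma\le C$. By Lemma \ref{Config}(i) and \eqref{Uhat},
$$\hat u_\sigma\ge\hat W/2\ge e^{-CS}\qquad\text{where }\sigma\le\rho\le1/\sigma.$$
Moreover $|Lu_\sigma-u_\sigma^p|$ is at most the sum of the $U_i^p$ over the anchors. This sum tends to zero locally uniformly in $\Omega$ as $\sigma\to0$. By interior estimates a subsequence converges locally uniformly to a solution, which is smooth and satisfies \eqref{Rate} with a constant depending only on $\G,A,s$.

For a general $\Lambda$, take finite sets $\Lambda_1\subseteq\Lambda_2\subseteq\dots$ with union dense in $\Lambda$. They satisfy \eqref{As} with the same $A$ and $s$, and $\dist(\cdot,\Lambda_j)\to\rho$ locally uniformly. The corresponding solutions satisfy \eqref{Rate} with one constant. So a subsequence converges on $\G\setminus\Lambda$ to the desired solution.

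(b)$\Rightarrow$(c) is trivial.

(c)$\Rightarrow$(a). Extend $\min(u,j)$ by the value $j$ on $\Lambda$. The resulting function $u_j$ is constant near $\Lambda$, so $Lu_j\ge u^p1_{\{u_j<j\}}$ on $\G$. By the weak Harnack inequality, its averages on any ball meeting $\G\setminus\Lambda$ stay bounded as $j\to\infty$. Hence $\Lambda$ has measure zero.

Let $B$ be a ball of radius $r$. By the maximum principle and monotone convergence, $u\ge G(u^p1_B)$. So $\mu=\int_Bu^p$ is finite, and $u\ge\mu r^{-2a}/C$ almost everywhere on $B$. Integrating, $\mu\ge\mu^pr^{-2}/C$, that is $\mu\le Cr^a$ (compare \cite{Li}). Therefore
\begin{equation}\label{Aikawa}
 \int_{B(x,r)}\rho^{-a-2}\le Cr^a\qquad\text{for all }x\text{ and }r.
\end{equation}
This is a condition of Aikawa type, which is known to improve itself and to control the Assouad dimension (see \cite{LT} and the references therein). We include the argument.

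By \eqref{Aikawa} there is $\vartheta\le1/2$ such that $\rho\ge\vartheta t$ on at least half of every ball of radius $t/2$. Fix $x$, and let $\mathcal J(t,r)$ be the integral of $\rho^{-a-2}$ over $B(x,r)\cap\{\rho<t\}$. Let $E$ be a maximal $t$-separated subset of $\Lambda\cap B(x,r+t)$. The balls $B(q,2t)$, $q\in E$, cover $B(x,r)\cap\{\rho<t\}$, and the balls $B(q,t/2)$ are disjoint. Hence
$$\mathcal J(t,r)\le Ct^a\,\#E\le C'\big(\mathcal J(t,r+2t)-\mathcal J(\vartheta t,r+2t)\big).$$
It follows that $\mathcal J(\vartheta t,r)\le\kappa\mathcal J(t,r+2t)$ with $\kappa=C'/(C'+1)$. Iterating, for $t=\vartheta^jr$ we get
$$t^a\,\#E\le C\mathcal J(t,3r)\le C\kappa^j\mathcal J(r,7r)\le C\kappa^jr^a.$$
Since $\kappa<1$, this is \eqref{As} for some $s<a$.
\end{proof}

It remains to pass from curvature bounds to the lower bound in \eqref{Rate}. In the Riemannian case an estimate of this kind was obtained in \cite{SY} from the Cheng--Yau gradient estimate. The following elementary argument covers both geometries.

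\begin{lemma}\label{Lower}
Let $\Lambda\subsetneq\G$ be closed and nonempty. Suppose that the contact form $u^{2/a}\theta_0$ on $\He^n\setminus\Lambda$, or the metric $u^{2/a}|dx|^2$ on $\R^N\setminus\Lambda$, is complete and has bounded Ricci tensor. In the first case suppose also that the torsion is bounded. Then $u\ge\rho^{-a}/C$.
\end{lemma}

\begin{proof}
Write $u^{1/a}=e^\varphi=1/w$. The Schouten tensor is a linear function of the Ricci tensor, hence is bounded. In the Riemannian case it equals $-\nabla^2\varphi+d\varphi\otimes d\varphi-\frac12|\nabla\varphi|^2|dx|^2$. In the CR case, in a unitary frame for $\theta_0$, the torsion and the Schouten tensor are (see \cite{Lee})
$$2i\varphi_{\alpha\beta}-4i\varphi_\alpha\varphi_\beta\qquad\text{and}\qquad-\varphi_{\alpha\bar\beta}-\varphi_{\bar\beta\alpha}-2\sum_\mu|\varphi_\mu|^2\delta_{\alpha\bar\beta}.$$
Contracting with the gradient, in both cases
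$$\nabla^2\varphi(\nabla\varphi,\nabla\varphi)=\tfrac12|\nabla\varphi|^4+O(e^{2\varphi}|\nabla\varphi|^2).$$
Put $y=|\nabla w|$. The field $w\nabla w/y$ is horizontal and has constant length in the new structure. By the last formula, along its integral curves
$$\dot y=w\,\nabla^2w(\nabla w,\nabla w)/y^2\ge\tfrac12y^2-C.$$
If $y^2>2C$ at some point, then $y$ blows up in finite time along the curve starting there. By completeness the curve stays in a compact set for finite times, a contradiction. Thus $|\nabla w|$ is bounded.

A shortest horizontal path from $x$ to $\Lambda$ has length at most $C\rho(x)$. Its length in the new structure is infinite, so the infimum of $w$ along it is zero. Hence $w(x)\le C\rho(x)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{CR} and \ref{Riem}]
Send a point of $\Sigma$ to infinity by the Cayley transform or the stereographic projection. The rest of $\Sigma$ becomes a nonempty closed set $\Lambda\subsetneq\G$. The distance of the sphere becomes comparable to $d(x,y)/((1+|x|)(1+|y|))$. Thus on the unit ball, and on each annulus $2^j\le|x|\le2^{j+1}$, $j\ge0$, the two distances are uniformly equivalent after rescaling. Covering the annuli separately and summing a geometric series, we see that \eqref{As} holds for $\Sigma$ with a given $s>0$ if and only if it holds for $\Lambda$. So $\dim_A\Sigma=\dim_A\Lambda$.

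Suppose that this dimension is less than $a$, and let $u$ be given by Theorem \ref{Main}. Rescale each ball $B(x,\rho(x)/2)$ to the unit ball. By \eqref{Rate} we obtain solutions bounded above and below by fixed positive constants, and hence with uniform interior bounds on all derivatives. So the curvature and the torsion are bounded, together with all their covariant derivatives. For the same reason the metric balls of some fixed radius are relatively compact, which gives completeness. In the CR case this holds both for the Carnot--Carath\'eodory distance and for the Webster metric.

Conversely, under assumption (c) of Theorem \ref{CR} a multiple of the conformal factor is a supersolution of \eqref{Eq}. Lemma \ref{Lower} and Theorem \ref{Main} then give $\dim_A\Lambda<a=n$. In Theorem \ref{Riem} the Ricci tensor is bounded below and has constant trace. So it is bounded, and the same argument applies.
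\end{proof}

\begin{thebibliography}{CLMR}
\bibitem[Af1]{Af1} C. Afeltra, \emph{Singular periodic solutions to a critical equation in the Heisenberg group}, arXiv:1908.02264.
\bibitem[Af2]{Af2} C. Afeltra, \emph{Singular solutions of the Yamabe problem in the Heisenberg group and their bifurcation}, arXiv:2012.12706.
\bibitem[BLU]{BLU} A. Bonfiglioli, E. Lanconelli, F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, 2007.
\bibitem[BH]{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[CGS]{CGS} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).
\bibitem[CT]{CT} J. S. Case, Y. Takeuchi, \emph{Non-homothetic complete periodic contact forms with constant Tanaka--Webster scalar curvature}, arXiv:2602.03241.
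\bibitem[CLMR]{CLMR} G. Catino, Y. Y. Li, D. D. Monticelli, A. Roncoroni, \emph{A Liouville theorem in the Heisenberg group}, arXiv:2310.10469.
\bibitem[CY]{CY} S. Chanillo, P. C. Yang, \emph{The singular CR Yamabe problem and Hausdorff dimension}, arXiv:2504.06888.
\bibitem[CM]{CM} H. Chen, L. Ma, \emph{Complete conformal metrics of constant positive scalar curvature with prescribed isolated singularities}, arXiv:2610.31058.
\bibitem[DFM]{DFM} M. del Pino, P. Felmer, M. Musso, \emph{Two-bubble solutions in the super-critical Bahri--Coron's problem}, Calc. Var. Partial Differential Equations 16 (2003).
\bibitem[Fo]{Fo} G. B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. 13 (1975).
\bibitem[FL]{FL} R. L. Frank, E. H. Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math. 176 (2012).
\bibitem[Go]{Go} W. M. Goldman, \emph{Complex hyperbolic geometry}, Oxford University Press, 1999.
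\bibitem[GMM]{GMM} C. Guidi, A. Maalaoui, V. Martino, \emph{Singular CR structures of constant Webster curvature and applications}, arXiv:1908.10696.
\bibitem[JL]{JL} D. Jerison, J. M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. 1 (1988).
\bibitem[Kap]{Kap} N. Kapouleas, \emph{Complete constant mean curvature surfaces in Euclidean three-space}, Ann. of Math. 131 (1990).
\bibitem[Kar]{Kar} A. Karakhanyan, \emph{Singular Yamabe problem for scalar flat metrics on the sphere}, arXiv:1711.01669.
\bibitem[Lab]{Lab} D. A. Labutin, \emph{Thinness for scalar-negative singular Yamabe metrics}, arXiv:math/0506226.
\bibitem[Lee]{Lee} J. M. Lee, \emph{Pseudo-Einstein structures on CR manifolds}, Amer. J. Math. 110 (1988).
\bibitem[LT]{LT} J. Lehrb\"ack, H. Tuominen, \emph{A note on the dimensions of Assouad and Aikawa}, J. Math. Soc. Japan 65 (2013).
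\bibitem[Li]{Li} J. Li, \emph{Classification of positive entire solutions of the CR Yamabe equation on the Heisenberg group}, arXiv:2608.10642.
\bibitem[LZ]{LZ} W. Li, H. Zhang, \emph{Singular Yamabe metrics on complements of closed sets}, arXiv:2610.21963.
\bibitem[Mal]{Mal} A. Malchiodi, \emph{Some new entire solutions of semilinear elliptic equations on $\R^n$}, Adv. Math. 221 (2009).
\bibitem[MU]{MU} A. Malchiodi, F. Uguzzoni, \emph{A perturbation result for the Webster scalar curvature problem on the CR sphere}, J. Math. Pures Appl. 81 (2002).
\bibitem[MP1]{MP1} R. Mazzeo, F. Pacard, \emph{A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis}, J. Differential Geom. 44 (1996).
\bibitem[MP2]{MP2} R. Mazzeo, F. Pacard, \emph{Constant scalar curvature metrics with isolated singularities}, Duke Math. J. 99 (1999).
\bibitem[MS]{MS} R. Mazzeo, N. Smale, \emph{Conformally flat metrics of constant positive scalar curvature on subdomains of the sphere}, J. Differential Geom. 34 (1991).
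\bibitem[Pa]{Pa} F. Pacard, \emph{The Yamabe problem on subdomains of even-dimensional spheres}, Topol. Methods Nonlinear Anal. 6 (1995).
\bibitem[Sch]{Sch} R. Schoen, \emph{The existence of weak solutions with prescribed singular behavior for a conformally invariant scalar equation}, Comm. Pure Appl. Math. 41 (1988).
\bibitem[SY]{SY} R. Schoen, S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988).
\end{thebibliography}

\end{document}
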